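\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Aut}{Aut}

\title{On the rank of free-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\psi$ be an automorphism of a finitely generated free group $F$.
We prove that $\rank(F\rtimes_\psi\Z)$ cannot be computed from $\psi$, even when $F$ is fixed and $F\rtimes_\psi\Z$ is hyperbolic.
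\end{abstract}

\maketitle

\section{Introduction}

The \emph{rank} of a group is the least size of a generating set, and the \emph{rank problem} for a class of groups asks for an algorithm that computes it.
Baumslag, Miller and Short \cite{BMS} showed that there is no such algorithm for hyperbolic groups.
Kapovich and Weidmann found one for torsion-free locally quasiconvex hyperbolic groups \cite{KW04}, and one for closed hyperbolic $3$-manifold groups \cite{KW05}.
In particular, one can compute the rank of a hyperbolic mapping torus of a closed surface group.

We study the same problem for the mapping tori $F_n\rtimes_\psi\Z$ of free groups, known as \emph{free-by-cyclic} groups.
Their rank is computable when $\psi$ has finite order as an outer automorphism \cite{Levitt}, and when $n=2$ \cite{LM}.
Dowdall and Taylor \cite{DT}, extending a theorem of Souto \cite{Souto} about surfaces, showed that the rank is $n+1$ when $\psi$ is a large power of an atoroidal, fully irreducible automorphism.
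Levitt and Metaftsis \cite{LM} raised the problem of computing the rank for $\psi$ of infinite order.
Often the answer can be read off from a finite quotient.

\begin{example}
If $\psi$ acts trivially on $H_1(F_n;\Z/2)$, then $F_n\rtimes_\psi\Z$ maps onto $(\Z/2)^{n+1}$, so its rank is $n+1$.
Every automorphism has a positive power of this kind.
\end{example}

Moreover, the known source of undecidability does not apply to these groups.

\begin{example}
The groups of \cite{BMS} come from the Rips construction \cite{Rips}.
They have a $2$-generated normal subgroup $N$ with a prescribed finitely presented quotient $Q$, and their rank detects whether $Q$ is trivial.
When $Q$ is infinite, $N$ is not finitely presented.
By contrast, every finitely generated subgroup of a free-by-cyclic group is finitely presented \cite{FH}.
\end{example}

Nevertheless, the rank problem for free-by-cyclic groups is unsolvable.

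\begin{theoremA}\label{thm:main}
For every sufficiently large $r$ there exist $n$ and a computable sequence $(\psi_m)_{m\in\Z}$ in $\Aut(F_n)$ such that each $F_n\rtimes_{\psi_m}\Z$ is hyperbolic of rank $r$ or $r+1$, and the set of $m$ for which the rank is $r$ is not recursive.
\end{theoremA}

It follows that the least number of orbits of an automorphism needed to generate $F_n$ is not computable, and that finite quotients do not determine the rank (Corollary~\ref{cor}).

The proof has two parts.
In Section~\ref{sec:carriers} we turn the question of whether a given tuple generates a free-by-cyclic group $G$ into a question about the rank of a larger free-by-cyclic group (Theorem~\ref{thm:reduction}).
The difficulty is the lower bound, since it must hold for all generating sets and cannot come from finite quotients.
We represent a generating set by a graph of groups, called a \emph{carrier}, and show that a carrier with the fewest edges is a single edge.
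The surgery that shortens carriers is due to Arzhantseva and Ol'shanskii \cite{AO}, and Kapovich and Schupp \cite{KS} adapted it to quotients of $\Z/2*\Z/3$.
Our folds are those of \cite{KWM}.
Lazarovich and Munro \cite{LaM} also work with carriers that have the fewest edges for their rank, and bound the number of their arcs as we do.

In Section~\ref{sec:actions} we construct a hyperbolic free-by-cyclic group in which one cannot decide whether a given tuple generates (Theorem~\ref{thm:generation}).
We make the group act on two copies of $\Z$ with finitely generated stabilizers, so that one element simulates a counter machine in Conway's arithmetic encoding \cite{Conway}.
The rescaling of $\Z$ across an edge group resembles the behaviour of the horizontal surfaces of Rubinstein and Wang \cite{RW}.
The closest earlier work that we know is by Kazachkov \cite{Kaz}, who proves undecidability of membership in certain right-angled Artin groups by reducing a connectivity problem to the membership of conjugates of one generator.
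Our test elements have the same form, but we use none of his results.

Throughout, a \emph{fibration} of a group is an epimorphism to $\Z$ whose kernel is a finitely generated free group.

\section{Carriers}\label{sec:carriers}

In this section $G$ is a hyperbolic group, $\varphi\colon G\to\Z$ is a fibration with kernel $F$, and $t\in G$ satisfies $\varphi(t)=1$.
We fix $k\ge3$ and a free group $X$ with basis $x_1,\dots,x_k$.
To each tuple $h=(h_1,\dots,h_k)\in F^k$ we will associate a free-by-cyclic group $G_h$, whose rank records whether $t,h_1,\dots,h_k$ generate $G$.

The relators of $G_h$ are made of many positive words of $X$.
The following lemma says that few of these words lie in one coset of a proper subgroup of small rank.

\begin{lemma}\label{lem:cosets}
Let $c=2k+3$.
If $K<X$ is a proper subgroup of rank at most $k+1$ and $a,b\in X$, then $a^{-1}Kb$ contains at most $(1-k^{-c})^{\lfloor \ell/c\rfloor}k^\ell$ positive words of length $\ell$.
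\end{lemma}

\begin{proof}
Let $Y$ be the smallest connected subgraph of the Schreier graph of $K\backslash X$ that contains the vertices $Ka$, $Kb$ and all immersed cycles.
A reduced word lies in $a^{-1}Kb$ exactly when it labels a path from $Ka$ to $Kb$, and such a path stays in $Y$.
The finite graph $Y$ has first Betti number at most $k+1$ and at most two leaves.
So it has at most $2k+2$ vertices of degree at least three.

It suffices to show that for each vertex $y$ of $Y$, some positive word of length $c$ labels no path in $Y$ starting at $y$.
Suppose this fails for $y$.
Let $B_j$ be the set of endpoints of the positive paths of length at most $j$ that start at $y$.
Every vertex in $B_{2k+2}$ has $k\ge3$ outgoing edges in $Y$, so $|B_{2k+2}|\le 2k+2$.
Hence $B_j=B_{j+1}$ for some $j$.
This finite set of cosets is invariant under every $x_i$, and therefore under $X$.
Thus $K$ has finite index $d\ge2$, and $\rank K=1+d(k-1)>k+1$, a contradiction.
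\end{proof}

Fix $\ell$ so large that $M:=k^{\ell-2}$ and $\epsilon:=(1-k^{-c})^{\lfloor\ell/c\rfloor}$ satisfy
\begin{equation}\label{eq:constants}
M\ge 200k\qquad\text{and}\qquad 64k^2\epsilon k^\ell\le M/2.
\end{equation}
Choose distinct positive words $u_{i,j}\in X$ of length $\ell$, for $1\le i\le k$ and $1\le j\le 2M$.
We call them \emph{markers}.

\begin{definition}
Let $X^{(0)},X^{(1)},X^{(2)}$ be copies of $X$, and write $u^{(j)}$ for the copy of $u\in X$ in $X^{(j)}$.
Let $F'=F*X^{(0)}*X^{(1)}*X^{(2)}$.
For $h\in F^k$, define an endomorphism $\psi_h$ of $F'$ by $\psi_h(f)=tft^{-1}$ for $f\in F$, and
\[
x_i^{(0)}\mapsto x_i^{(1)},\qquad
x_i^{(1)}\mapsto x_i^{(2)},\qquad
x_i^{(2)}\mapsto h_i\,x_i^{(0)}\prod_{j=1}^{M}u_{i,2j-1}^{(1)}u_{i,2j}^{(2)}.
\]
It is surjective, hence an automorphism of the finitely generated free group $F'$.
We set
\[
G_h=\gen{F',t\mid tft^{-1}=\psi_h(f)\text{ for }f\in F'}.
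\]
\end{definition}

We regard $G=F\rtimes\gen t$ and $X=X^{(0)}$ as subgroups of $G_h$.

\begin{lemma}\label{lem:standard}
$G_h=\gen{t,X}$ if and only if $G=\gen{t,h_1,\dots,h_k}$.
\end{lemma}

\begin{proof}
The subgroup $\gen{t,X}$ contains $X^{(1)}$ and $X^{(2)}$, and hence every $h_i$.
This gives one direction.
For the other, let $N=F\cap\gen{t,h_1,\dots,h_k}$ and $N'=N*X^{(0)}*X^{(1)}*X^{(2)}$.
Then $\psi_h(N')=N'$, so $N'\gen t$ is a subgroup containing $t$ and $X$.
If it is all of $G_h$, then $N'=F'$, and so $N=F$.
\end{proof}

Let $\Gamma=G*X$.
Eliminating $X^{(1)}$ and $X^{(2)}$ from the presentation shows that $G_h$ is the quotient of $\Gamma$ by the relators
\[
R_i=x_i^{-1}\,(t^{-3}h_i)\,x_i\;t\;u_{i,1}\,t\,u_{i,2}\;t^{-1}\;u_{i,3}\,t\,u_{i,4}\;t^{-1}\cdots\,t^{-1}\;u_{i,2M-1}\,t\,u_{i,2M}\;t
\]
for $1\le i\le k$.
Each $R_i$ is cyclically reduced in the free product $\Gamma$ and has $L:=4M+4$ syllables.
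Note that each marker is a single syllable, as is $t^{-3}h_i\ne1$.

We use small cancellation theory over free products in the following form.

\begin{lemma}[{\cite[Ch.~V, Thm~9.3]{LS}, \cite{Pankratev}; see also \cite{Osin}}]\label{lem:sc}
Let $\mathcal R$ be a finite set of cyclically reduced elements of a free product of two groups, each with $L$ syllables.
Suppose that its symmetrization satisfies $C'(\mu)$ with $\mu\le1/6$.
Then the normal form of every nontrivial element of the normal closure of $\mathcal R$ contains more than $(1-3\mu)L$ consecutive syllables of a cyclic permutation of an element of $\mathcal R^{\pm1}$.
If both factors are hyperbolic, then so is the quotient by this normal closure.
\end{lemma}

\begin{lemma}\label{lem:pieces}
The symmetrization of $\{R_1,\dots,R_k\}$ satisfies $C'(8/L)$.
In particular, $G_h$ is hyperbolic.
\end{lemma}

\begin{proof}
Suppose that two elements $R,R'$ of the symmetrization have a common semi-reduced prefix $b_1\cdots b_q$ with $q\ge8$ syllables.
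Then $b_2,\dots,b_7$ are whole syllables of the underlying cyclic words.
Three of them lie in $X$, so some $b_j$ is a marker or the inverse of one.
Such a syllable occurs exactly once in the cyclic words $R_1^{\pm1},\dots,R_k^{\pm1}$.
Conjugation by $b_1\cdots b_{j-1}$ therefore takes $R$ and $R'$ to the same element, and $R=R'$.
So pieces have at most $7$ syllables.
Also $8/L\le1/6$ by \eqref{eq:constants}.
\end{proof}

\begin{definition}[Carrier]
A \emph{labelled graph} is a finite connected bipartite graph $A$ with the following data.
Each vertex $v$ has a \emph{type} $\Gamma_v\in\{G,X\}$, and adjacent vertices have different types.
Each vertex $v$ has a finitely generated subgroup $K_v\le\Gamma_v$.
Each oriented edge $e$ starting at $v$ has an element $a_e\in\Gamma_v$.
We write $\bar e$ for the reverse of $e$, and put
\[
\rank A=b_1(A)+\sum_v\rank K_v.
\]

A \emph{path} is a sequence $\gamma=(g_0,e_1,g_1,\dots,e_q,g_q)$, where $e_1\cdots e_q$ is an edge path with vertices $v_0,\dots,v_q$, and $g_j\in K_{v_j}$.
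It is \emph{reduced} if $g_j\neq1$ whenever $e_{j+1}=\bar e_j$.
For $0<j<q$ we say that $\gamma$ \emph{reads}
\[
\sigma_j=a_{\bar e_j}^{-1}\,g_j\,a_{e_{j+1}}\in\Gamma_{v_j}
\]
at $v_j$.
The \emph{label} of $\gamma$ is
\begin{equation}\label{eq:label}
(g_0a_{e_1})\,\sigma_1\cdots\sigma_{q-1}\,(a_{\bar e_q}^{-1}g_q)\in\Gamma,
\end{equation}
or $g_0$ if $q=0$.
Thus each edge $e$ contributes $a_ea_{\bar e}^{-1}$ to the label.

View $A$ as a graph of groups with trivial edge groups.
The elements of $\pi_1(A,v)$ are the reduced closed paths at $v$, and labels define a homomorphism $\pi_1(A,v)\to\Gamma$.
We call $A$ a \emph{carrier} if the composition $\pi_1(A,v)\to\Gamma\to G_h$ is onto for one, and hence every, vertex $v$.
A carrier is \emph{minimal} if its rank is at most $\rank G_h$ and no such carrier has fewer edges.
\end{definition}

Let $v,w$ be vertices of a labelled graph, and let $b_0,\dots,b_q$, with $q\ge1$, lie alternately in the two factors, where $b_0\in\Gamma_v$ and $b_q\in\Gamma_w$.
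Then we can attach an arc of $q$ edges from $v$ to $w$, with trivial groups at its interior vertices, whose label is $b_0\cdots b_q$.
This raises the rank by one.
Starting from one vertex with trivial group and attaching a closed arc for each of $\rank G_h$ generators, we obtain a carrier of rank $\rank G_h$.
So minimal carriers exist.

\begin{lemma}\label{lem:minimal}
Let $A$ be a minimal carrier.
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} $A$ has an edge, and $K_v\ne1$ for every leaf $v$.
\item\label{M2} If $e\neq e'$ start at the same vertex $v$, then $K_va_e\ne K_va_{e'}$.
\item\label{M3} Some reduced path in $A$ has $L-24$ edges and reads $L-25$ consecutive syllables of one of the cyclic words $R_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{M1} Both $G$ and $X$ are proper subgroups of $G_h$, so $A$ has an edge.
A leaf with trivial group could be deleted.

\ref{M2} Suppose $K_va_e=K_va_{e'}$.
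Multiplying $a_{e'}$ on the left by an element of $K_v$ does not change the image of $\pi_1(A,v)$ in $\Gamma$, so we may assume $a_e=a_{e'}$.
Let $w,w'$ be the terminal vertices of $e,e'$.

If $w=w'$, delete $e'$ and add the generator $a_{\bar e}a_{\bar e'}^{-1}$ to $K_w$.
If $w\ne w'$, put $g=a_{\bar e}a_{\bar e'}^{-1}$, replace $K_{w'}$ by $gK_{w'}g^{-1}$, and replace $a_f$ by $ga_f$ for every edge $f$ starting at $w'$.
This does not change the image of $\pi_1(A,v)$, and afterwards $a_{\bar e}=a_{\bar e'}$.
Now identify $e$ with $e'$ and $w$ with $w'$, and give the new vertex the group $\gen{K_w,K_{w'}}$.

In both cases the rank does not increase, and the label of every closed path at $v$ is still the label of such a path.
We have found a carrier with fewer edges, contradicting minimality.

\ref{M3} By \ref{M1}, the group $\pi_1(A,v)$ is infinite cyclic or a nontrivial free product.
On the other hand, $G_h$ is an extension of one infinite finitely generated group by another, so it is one-ended.
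Therefore some nontrivial reduced closed path $\gamma$ has trivial image in $G_h$.
Since $G$ and $X$ embed in $G_h$ and $A$ is bipartite, $\gamma$ has $q\ge2$ edges.
By \ref{M2}, the elements $\sigma_1,\dots,\sigma_{q-1}$ read by $\gamma$ are nontrivial.
So \eqref{eq:label} is the normal form of a nontrivial element of $\Gamma$, once its first and last factors are omitted if trivial.
By Lemmas~\ref{lem:sc} and~\ref{lem:pieces}, this normal form contains $L-23$ consecutive syllables of a cyclic word $R_i^{\pm1}$.
Discarding the first and the last of them leaves $L-25$ consecutive terms of $\sigma_1,\dots,\sigma_{q-1}$.
The corresponding subpath of $\gamma$, or its reverse, is the required path.
\end{proof}

\begin{theoremA}\label{thm:reduction}
For every $h\in F^k$ we have $\rank G_h\ge k+1$, with equality if and only if $G=\gen{t,h_1,\dots,h_k}$.
\end{theoremA}

\begin{proof}
Suppose $\rank G_h\le k+1$.
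By Lemma~\ref{lem:standard}, it suffices to prove that $\rank G_h=k+1$ and $G_h=\gen{t,X}$.

Let $A$ be a minimal carrier, and let $\gamma=(1,e_1,g_1,\dots,e_q,1)$ be a path as in \ref{M3}.
Here $q=L-24$, and $\gamma$ reads $\sigma_1,\dots,\sigma_{q-1}$, where $\sigma_1\cdots\sigma_L$ is a cyclic permutation of $R_i$.

Call a vertex $v$ a \emph{node} if $\deg v\ne2$, or $K_v\ne1$, or $v$ is an endpoint of $\gamma$.
The nodes cut $A$ into \emph{arcs}.
A reduced path cannot turn back at a vertex with trivial group, so $\gamma$ is a concatenation of arcs.

\begin{claim}\label{claim:arcs}
There are at most $4k$ arcs.
\end{claim}

\begin{proof}
Let $b=b_1(A)$, and let $s$ be the number of vertices with nontrivial group.
Then $b+s\le k+1$, and $A$ has at most $s$ leaves by \ref{M1}.
Since $\sum_v(\deg v-2)=2b-2$, at most $2b-2+s$ vertices have degree at least three.
Thus the number of nodes is at most $(2b-2+s)+s+2\le 2k+2$.
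The number of arcs exceeds it by $b-1\le k$.
\end{proof}

\begin{claim}\label{claim:surgery}
An arc that $\gamma$ crosses exactly once has at most $24$ edges.
\end{claim}

\begin{proof}
Let $\beta$ be such an arc.
Attach to $A$ a new arc $\eta$ with $24$ edges, running from the end of $\gamma$ to its start, with label
\[
(a_{\bar e_q}\sigma_q)\,\sigma_{q+1}\cdots\sigma_{L-1}\,(\sigma_La_{e_1}^{-1}).
\]
The closed path $\gamma\eta$ has label $a_{e_1}\sigma_1\cdots\sigma_La_{e_1}^{-1}$, which is trivial in $G_h$, and it crosses $\beta$ once.
The rest of $\gamma\eta$ therefore gives a path that joins the endpoints of $\beta$, avoids its interior, and has the same label as $\beta$ in $G_h$.
So deleting the interior of $\beta$ leaves a carrier, whose rank is that of $A$.
By minimality, $\beta$ has no more edges than $\eta$.
\end{proof}

Call a marker of $R_i$ \emph{good} if $\gamma$ reads it at a vertex $v$ with $K_v=X$.

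\begin{claim}\label{claim:good}
For some $j$, both $u_{i,2j-1}$ and $u_{i,2j}$ are good.
\end{claim}

\begin{proof}
We show that fewer than $M$ of the $2M$ markers of $R_i$ fail to be good.
There are three ways to fail.

\textbf{Case 1:} the marker is one of $\sigma_q,\dots,\sigma_L$.
There are at most $13$ such markers.

\textbf{Case 2:} the marker is read at an interior vertex of an arc $\beta$.
Every crossing of $\beta$ then reads this marker or its inverse at that vertex.
The marker occurs once in $R_i$ and its inverse does not occur, so $\gamma$ crosses $\beta$ once.
By Claim~\ref{claim:surgery}, $\beta$ has at most $12$ interior vertices of type $X$.
By Claim~\ref{claim:arcs}, there are at most $48k$ such markers in total.

\textbf{Case 3:} the marker is read at a node $v$ with $K_v\ne X$.
Then it lies in $a_e^{-1}K_va_{e'}$ for two oriented edges $e,e'$ starting at $v$, possibly equal.
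At most $8k$ oriented edges start at nodes, and $\rank K_v\le k+1$.
By Lemma~\ref{lem:cosets} and \eqref{eq:constants}, there are at most $64k^2\epsilon k^\ell\le M/2$ such markers.

Finally, $13+48k+M/2<M$ by \eqref{eq:constants}.
\end{proof}

Since $2k>k+1$, only one vertex $v$ has $K_v=X$.
By \ref{M2}, only one edge $e$ starts at $v$.
Let $w$ be its other endpoint.
By Claim~\ref{claim:good}, $\gamma$ reads the consecutive syllables $u_{i,2j-1},\,t,\,u_{i,2j}$ at $v,w,v$.
Hence
\[
t\in a_{\bar e}^{-1}K_wa_{\bar e}.
\]
In particular $K_w\ne1$, so $k+1\le\rank A\le\rank G_h$, and both inequalities are equalities.
It follows that $A$ is a tree, $K_w$ is cyclic, and all vertex groups other than $K_v$ and $K_w$ are trivial.
By \ref{M1}, $A$ is the single edge $e$.

As $\varphi(t)=1$, the only cyclic subgroup of $G$ containing $t$ is $\gen t$.
So $a_{\bar e}^{-1}K_wa_{\bar e}=\gen t$, and the image of $\pi_1(A,v)$ is generated by $X$ and $a_eta_e^{-1}$.
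Since $a_e\in X$, we conclude that $G_h=\gen{t,X}$.
\end{proof}

\section{Actions on the integers}\label{sec:actions}

We now find tuples to which Theorem~\ref{thm:reduction} can be applied.
Permutations and groups act on the right.

\begin{definition}[{\cite{Kohl}}]
Let $a+b\Z$ and $a'+b'\Z$ be disjoint residue classes, where $b,b'\ge2$.
The associated \emph{class transposition} is the permutation of $\Z$ that exchanges $a+bj$ and $a'+b'j$ for every $j\in\Z$, and fixes all other integers.
\end{definition}

The next lemma combines Conway's encoding of counter machines \cite{Conway} with the tree traversal that Lange, McKenzie and Tapp \cite{LMT} use to make a computation reversible.

\begin{lemma}\label{lem:permutation}
Some finite product $f$ of class transpositions has an orbit that is not a recursive subset of $\Z$.
\end{lemma}

\begin{proof}
Fix a deterministic counter machine with undecidable halting problem \cite{Minsky}.
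In each step it either increments a counter, or tests a counter for zero and decrements it if it is positive, and then it changes state.
We may assume that it has one halting state and empties its counters before entering it.
We let the halting state step to itself.

Assign distinct primes to the states and the counters, let $T$ be their product, and let $\pi$ be another prime.
Suppose that at time $\tau$ the state has prime $p_0$, and the counters with primes $p_1,p_2,\dots$ hold $n_1,n_2,\dots$.
The \emph{code} of this configuration is $\pi^\tau p_0\prod_{i\ge1} p_i^{n_i}$.
One step multiplies the code by a positive rational number $\mu_a$, which depends only on the residue $a\in\{0,\dots,T-1\}$ of the code modulo $T$.
The denominator of $\mu_a$ divides both $a$ and $T$, and the $\pi$-adic valuation of $\mu_a$ is one.
Put $\mu_a=\pi$ if no code has residue $a$, and define $\theta\colon\Z\to\Z$ by
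\[
\theta(a+Tj)=\mu_aa+\mu_aTj.
\]
Let $x_0$ be the code of the halting configuration at time zero.
Let $S$ be the set of positive integers whose forward $\theta$-orbit meets that of $x_0$.
The code of a configuration at time zero lies in $S$ exactly when the machine halts from it.
So $S$ is not recursive.

Identify $\Z\times\{0,\dots,T\}$ with $\Z$ by $(x,a)\mapsto(T+1)x+a$.
Let $\rho$ be the permutation that adds one to the second coordinate modulo $T+1$.
Let $\alpha$ be the involution that exchanges $(x,T)$ and $(\theta(x),a)$ whenever $x$ has residue $a$ modulo $T$, and fixes all other points.
It is well defined because $\theta$ is injective on each residue class.
Both $\rho$ and $\alpha$ are products of $T$ class transpositions.
Let $f$ be $\alpha$ followed by $\rho$.
The set $S\times\{0,\dots,T\}$ is $f$-invariant, and we will show that it is a single orbit.

For $x\in S$, let $B_x$ be the set of integers whose forward $\theta$-orbit contains $x$.
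We claim that iterating $f$ from $(x,0)$ visits every point of $B_x\times\{0,\dots,T\}$ and arrives at $(x,T)$.
The proof is by induction on the $\pi$-adic valuation of $x$.
Let $a<T$.
If $\alpha$ fixes $(x,a)$, then $f$ sends it to $(x,a+1)$.
Otherwise $\alpha$ sends $(x,a)$ to $(x',T)$, where $\theta(x')=x$, and $f$ sends it to $(x',0)$.
The valuation of $x'$ is smaller than that of $x$.
So the iteration visits all of $B_{x'}\times\{0,\dots,T\}$, arrives at $(x',T)$, and then moves to $(x,a+1)$.
Every preimage $x'$ of $x$ arises from some $a$, which proves the claim.
Any two elements of $S$ lie in a common $B_x$, and the lemma follows.
\end{proof}

Our group is built by repeated use of the following lemma.

\begin{lemma}\label{lem:hnn}
Let $G$ be a hyperbolic group with a fibration $\varphi$, and let $c\in G$ satisfy $\varphi(c)=1$.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} If $\varphi(d)=1$ and $d$ is not conjugate to $c$, then $G'=\gen{G,s\mid s^{-1}cs=d}$ is hyperbolic, and every extension of $\varphi$ to $G'$ is a fibration.
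\item\label{H2} If $1\ne\nu\in G$, then $c\nu^j$ is not conjugate to $c$ for all large $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $G$ is torsion-free and hyperbolic.
So each nontrivial element lies in a unique maximal cyclic subgroup.
This subgroup is malnormal, and it is the stabilizer of each of the two fixed points of the element in $\partial G$.

\ref{H1} The subgroups $\gen c$ and $\gen d$ are maximal cyclic, since $\varphi(c)=\varphi(d)=1$.
If $g^{-1}\gen cg\cap\gen d\ne1$, then these two subgroups coincide, and applying $\varphi$ gives $g^{-1}cg=d$, contrary to the hypothesis.
An HNN extension of a torsion-free hyperbolic group along two non-conjugate maximal cyclic subgroups is hyperbolic \cite{BF,KM}, so $G'$ is hyperbolic.

Extend $\varphi$ to $G'$.
Replacing $s$ by $c^{-\varphi(s)}s$ preserves the defining relation, so we may assume $\varphi(s)=0$.
Let $F$ be the kernel of $\varphi$ in $G$, and write $d=gc$ with $g\in F$.
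The relation becomes $csc^{-1}=sg$.
Hence $G'=(F*\gen s)\rtimes\gen c$, and the kernel of $\varphi$ in $G'$ is $F*\gen s$.

\ref{H2} Let $\nu^+,\nu^-\in\partial G$ be the attracting and repelling points of $\nu$.
If $c\nu^+=\nu^-$, then $c\nu c^{-1}$ lies in the maximal cyclic subgroup containing $\nu$.
By malnormality so does $c$, and then $c\nu^+=\nu^+$, a contradiction.
So $c\nu^j$ and $(c\nu^j)^{-1}$ converge to the distinct points $c\nu^+$ and $\nu^-$.
Their Gromov product at the identity stays bounded while their length tends to infinity.
Therefore the stable translation length of $c\nu^j$, which is a conjugacy invariant, tends to infinity.
\end{proof}

\begin{theoremA}\label{thm:generation}
There exist a hyperbolic group $G$, a fibration $\varphi\colon G\to\Z$ with kernel $F$, elements $t,z\in G$ with $\varphi(t)=1$, an integer $k_0$, and a computable sequence of tuples $(h_m)_{m\in\Z}$ in $F^{k_0}$ with the following properties.
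The set of $m$ with $\gen{t,h_m}=G$ is not recursive, and $\gen{t,h_m,z}=G$ for every $m$.
\end{theoremA}

\begin{proof}
Let $f$ be given by Lemma~\ref{lem:permutation}, let $O\subset\Z$ be a non-recursive orbit of $f$, and fix $o\in O$.
We construct hyperbolic groups $P<G_1<G_2<G$, extending a fibration $\varphi$ at each step.

Start with any hyperbolic group $P_0$ having a fibration $\varphi$ with nontrivial kernel.
Such groups exist, see \cite{BFH,Brinkmann}.
Choose $p\in P_0$ with $\varphi(p)=1$.
By \ref{H2}, there is $d\in P_0$ with $\varphi(d)=1$ that is not conjugate to $p$.
Let
\[
P=\gen{P_0,s_0\mid s_0^{-1}ps_0=d}.
\]
Extend $\varphi$ to $P$ in two ways: to $\varphi$ with $\varphi(s_0)=0$, and to $\chi$ with $\chi(s_0)=1$.
By \ref{H1}, $P$ is hyperbolic and both maps are fibrations.
The map $(\chi,\varphi)\colon P\to\Z^2$ sends $p$ to $(1,1)$ and $t:=ps_0^{-1}$ to $(0,1)$, so it is onto.

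Let $\Omega=\Z\sqcup\Z'$, where $\Z'$ is a second copy of $\Z$.
Let $g\in P$ act on $\Z$ by adding $\chi(g)$, and on $\Z'$ by adding $\varphi(g)$.
Fix a nontrivial element $\nu\in[P,P]$.
It acts trivially on $\Omega$.

For a residue class $C=a+b\Z$ with $b\ge2$, let $\iota_C$ be the involution of $\Omega$ that exchanges $a+bj\in\Z$ with $j\in\Z'$ for all $j$, and fixes the rest of $\Z$.
If $C$ and $C'$ are disjoint, then $\iota_C\iota_{C'}\iota_C$ acts on $\Z$ as their class transposition.
So there are classes $C_i=a_i+b_i\Z$, for $1\le i\le l$, such that some product of the $\iota_{C_i}$ restricts to $f$ on $\Z$.
Choose $c_i\in P$ with $\chi(c_i)=b_i$ and $\varphi(c_i)=1$.
The key point is that $c_i$ commutes with $\iota_{C_i}$ as a permutation of $\Omega$.

Applying Lemma~\ref{lem:hnn} $l$ times, we find exponents $j_i$ such that
\[
G_1=\gen{P,s_1,\dots,s_l\mid s_i^{-1}c_is_i=c_i\nu^{j_i}\text{ for }1\le i\le l}
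\]
is hyperbolic, and $\varphi$ extends to a fibration with $\varphi(s_i)=0$.
Letting $s_i$ act as $\iota_{C_i}$ extends the action on $\Omega$ to $G_1$.
Let $H\le G_1$ be the stabilizer of $o$.
Note that $\ker\chi\le H$, and in particular $t\in H$.

\begin{claim}\label{claim:stabilizer}
$H$ is finitely generated, and $G_1=\gen{H,p}$.
\end{claim}

\begin{proof}
Consider the action of $H$ on the Bass--Serre tree of $G_1$, viewed as a multiple HNN extension of $P$.
The $H$-orbits of vertices correspond to the $P$-orbits in $oG_1\subset\Omega$, of which there are at most two.
The $H$-orbits of edges of type $s_i$ correspond to the $\gen{c_i}$-orbits in $oG_1$, of which there are at most $b_i+1$.
The stabilizer in $H$ of the vertex $gP$ is conjugate to the stabilizer in $P$ of the point $og$.
This is the kernel of one of the two fibrations of $P$.
So $H$ is the fundamental group of a finite graph of groups with finitely generated vertex groups, and it is finitely generated.

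For the second statement, we have $P=\gen{\ker\chi,p}$.
Since $b_i\ge2$, the element $s_i$ fixes some point $o+j=op^j$ of $\Z$.
Hence $p^js_ip^{-j}\in H$.
\end{proof}

Some word in $s_1,\dots,s_l$ acts on $\Z$ as $f$.
Multiplying it by $t$, we obtain $e\in G_1$ that acts on $\Z$ as $f$ and has $\varphi(e)=1$.
By \ref{H2}, some element $e'=e\nu^j$ is not conjugate to $e$.
The elements $e$ and $e'$ act on $\Omega$ in the same way.
Define
\[
G_2=\gen{G_1,z\mid z^{-1}ez=e'}\qquad\text{and}\qquad G=\gen{G_2,y\mid y^{-1}zy=p},
\]
with $\varphi(z)=1$ and $\varphi(y)=0$.
The elements $z$ and $p$ are not conjugate in $G_2$, because their exponent sums in $z$ differ.
By \ref{H1}, $G$ is hyperbolic and $\varphi$ is a fibration of $G$.
For $m\in\Z$, put
\[
K_m=\gen{H,\ p^mzp^{-m}}\le G_2\qquad\text{and}\qquad H_m=\gen{K_m,y}\le G.
\]
The subgroup $\gen{H_m,z}$ contains $p=y^{-1}zy$, so it equals $G$ by Claim~\ref{claim:stabilizer}.

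\begin{claim}\label{claim:generate}
$H_m=G$ if and only if $o+m\in O$.
\end{claim}

\begin{proof}
Suppose $o+m\in O$.
Then $op^m=oe^j=o(e')^j$ for some $j\in\Z$.
So $p^m=ge^j=g'(e')^j$ with $g,g'\in H$, and
\[
p^mzp^{-m}=g\,e^jz(e')^{-j}\,(g')^{-1}=gz(g')^{-1}.
\]
Hence $z\in H_m$, and $H_m=G$.

Now suppose $o+m\notin O$.
Let $z$ act on $\Omega$ as $f$ on $O$ and as the identity elsewhere.
This permutation commutes with $e$, so we obtain an action of $G_2$ on $\Omega$.
Since $z$ fixes $o+m$, the group $K_m$ fixes $o$.
The orbit $O$ is infinite, as it is not recursive, so no nonzero power of $z$ fixes $o$.
Neither does any nonzero power of $p$.
Therefore
\[
K_m\cap\gen z=K_m\cap\gen p=1.
\]
Every element of $H_m$ can be written as $g_0y^{\epsilon_1}g_1\cdots y^{\epsilon_q}g_q$, with $g_i\in K_m$, $\epsilon_i=\pm1$, and $g_i\ne1$ whenever $\epsilon_{i+1}=-\epsilon_i$.
Such a word contains no pinch.
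By Britton's lemma, it lies in $G_2$ only if $q=0$.
So $H_m\cap G_2=K_m$, and $p\notin H_m$.
\end{proof}

Finally, $H_m$ is generated by $t$ together with $y$, $p^mzp^{-m}$ and a fixed finite generating set of $H$.
Replace each of the latter elements $g$ by $gt^{-\varphi(g)}$, and let $h_m$ be the resulting tuple in $F$.
Its length $k_0$ is independent of $m$.
Since $G=F\rtimes\gen t$ is a fixed group, the entries of $h_m$ can be computed from $m$ as words in a fixed basis of $F$.
We have $\gen{t,h_m}=H_m$, so the theorem follows from Claim~\ref{claim:generate}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G,F,t,z,k_0$ and $h_m$ be as in Theorem~\ref{thm:generation}, and let $r=k+1$ with $k\ge\max\{k_0,3\}$.
Add trivial entries to $h_m$, so that $h_m\in F^k$.
Let $\psi_m=\psi_{h_m}$ be the automorphism constructed in Section~\ref{sec:carriers}.
It is an automorphism of a fixed free group of rank $n=\rank F+3k$, and it is computable from $m$.
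Its mapping torus $G_{h_m}$ is hyperbolic by Lemma~\ref{lem:pieces}.

The subgroup $\gen{t,X}$ of $G_{h_m}$ contains the entries of $h_m$.
So $t,x_1,\dots,x_k,z$ generate $G_{h_m}$, and its rank is at most $r+1$.
By Theorem~\ref{thm:reduction}, the rank is at least $r$, and it equals $r$ exactly when $\gen{t,h_m}=G$.
The set of such $m$ is not recursive.
\end{proof}

\begin{corollary}\label{cor}
Let $r$, $n$ and $\psi_m$ be as above.
\begin{enumerate}
\item No algorithm decides, given $m$, whether $F_n$ is generated by $r-1$ orbits of $\psi_m$.
\item For infinitely many $m$, the group $F_n\rtimes_{\psi_m}\Z$ has rank $r+1$, although each of its finite quotients has rank at most $r$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) If $r-1$ orbits generate $F_n$, then the mapping torus has rank at most $r$.
Conversely, if its rank is $r$, then it equals $\gen{t,X}$, and so the orbits of $x_1,\dots,x_k$ generate $F_n$.

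(2) The set of $m$ for which the rank is $r$ is recursively enumerable.
So is the set of $m$ for which some finite quotient has rank greater than $r$.
These sets are disjoint.
If their union were cofinite, then the first would be recursive.
\end{proof}

Two questions remain open.

\begin{question}[Levitt--Metaftsis \cite{LM}]
Given $\psi\in\Aut(F_n)$, can one decide whether a single orbit of $\psi$ generates $F_n$?
\end{question}

Our construction needs a number of orbits that depends on the size of the counter machine, and it gives no information about this case.

\begin{question}
Is the rank of $F_n\rtimes_\psi\Z$ computable when $\psi$ is fully irreducible?
\end{question}

The automorphisms $\psi_m$ all preserve the proper free factor $F$.
Fully irreducible automorphisms are closer to pseudo-Anosov maps of closed surfaces, for which the rank is computable \cite{KW05}.

\begin{thebibliography}{99}

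\bibitem{AO} G.~N. Arzhantseva and A.~Yu. Ol'shanskii, \emph{The class of groups all of whose subgroups with lesser number of generators are free is generic}, Math. Notes 59 (1996), 350--355.

\bibitem{BMS} G.~Baumslag, C.~F. Miller III and H.~Short, \emph{Unsolvable problems about small cancellation and word hyperbolic groups}, Bull. London Math. Soc. 26 (1994), 97--101.

\bibitem{BF} M.~Bestvina and M.~Feighn, \emph{A combination theorem for negatively curved groups}, J. Differential Geom. 35 (1992), 85--101; addendum and correction, ibid. 43 (1996), 783--788.

\bibitem{BFH} M.~Bestvina, M.~Feighn and M.~Handel, \emph{Laminations, trees, and irreducible automorphisms of free groups}, Geom. Funct. Anal. 7 (1997), 215--244.

\bibitem{Brinkmann} P.~Brinkmann, \emph{Hyperbolic automorphisms of free groups}, Geom. Funct. Anal. 10 (2000), 1071--1089.

\bibitem{Conway} J.~H. Conway, \emph{Unpredictable iterations}, Proceedings of the 1972 Number Theory Conference, University of Colorado, Boulder, 1972, 49--52.

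\bibitem{DT} S.~Dowdall and S.~J. Taylor, \emph{Rank and Nielsen equivalence in hyperbolic extensions}, Internat. J. Algebra Comput. 29 (2019); arXiv:1706.02368.

\bibitem{FH} M.~Feighn and M.~Handel, \emph{Mapping tori of free group automorphisms are coherent}, Ann. of Math. 149 (1999), 1061--1077.

\bibitem{KS} I.~Kapovich and P.~Schupp, \emph{Random quotients of the modular group are rigid and essentially incompressible}, J. Reine Angew. Math. 628 (2009), 91--119.

\bibitem{KW04} I.~Kapovich and R.~Weidmann, \emph{Freely indecomposable groups acting on hyperbolic spaces}, Internat. J. Algebra Comput. 14 (2004), 115--171.

\bibitem{KW05} I.~Kapovich and R.~Weidmann, \emph{Kleinian groups and the rank problem}, Geom. Topol. 9 (2005), 375--402.

\bibitem{KWM} I.~Kapovich, R.~Weidmann and A.~Myasnikov, \emph{Foldings, graphs of groups and the membership problem}, Internat. J. Algebra Comput. 15 (2005), 95--128.

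\bibitem{Kaz} I.~Kazachkov, \emph{The membership problem for right-angled Artin groups and mapping class groups}, arXiv:2611.37215.

\bibitem{KM} O.~Kharlampovich and A.~Myasnikov, \emph{Hyperbolic groups and free constructions}, Trans. Amer. Math. Soc. 350 (1998), 571--613.

\bibitem{Kohl} S.~Kohl, \emph{A simple group generated by involutions interchanging residue classes of the integers}, Math. Z. 264 (2010), 927--938.

\bibitem{LMT} K.-J. Lange, P.~McKenzie and A.~Tapp, \emph{Reversible space equals deterministic space}, J. Comput. System Sci. 60 (2000), 354--367.

\bibitem{LaM} N.~Lazarovich and Z.~Munro, \emph{On intersections of locally quasiconvex subgroups}, arXiv preprint, 2026.

\bibitem{Levitt} G.~Levitt, \emph{Generalized Baumslag--Solitar groups: rank and finite index subgroups}, Ann. Inst. Fourier 65 (2015), 725--762.

\bibitem{LM} G.~Levitt and V.~Metaftsis, \emph{Rank of mapping tori and companion matrices}, Enseign. Math. 58 (2012); arXiv:1004.2649.

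\bibitem{LS} R.~C. Lyndon and P.~E. Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem{Minsky} M.~L. Minsky, \emph{Computation: finite and infinite machines}, Prentice-Hall, 1967.

\bibitem{Osin} D.~V. Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006), no.~843.

\bibitem{Pankratev} A.~E. Pankrat'ev, \emph{Hyperbolic products of groups}, Moscow Univ. Math. Bull. 54 (1999), no.~2, 9--12.

\bibitem{Rips} E.~Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. 14 (1982), 45--47.

\bibitem{RW} J.~H. Rubinstein and S.~Wang, \emph{$\pi_1$-injective surfaces in graph manifolds}, Comment. Math. Helv. 73 (1998), 499--515.

\bibitem{Souto} J.~Souto, \emph{The rank of the fundamental group of certain hyperbolic $3$-manifolds fibering over the circle}, The Zieschang Gedenkschrift, Geom. Topol. Monogr. 14, 2008.

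\end{thebibliography}

\end{document}
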